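\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\renewcommand\thesection{\Roman{section}}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\renewcommand\thethm{\arabic{section}.\arabic{thm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand\PP{\mathbb P}
\newcommand\CC{\mathbb C}
\newcommand\OO{\mathscr O}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\ch{\operatorname{ch}}
\newcommand\reg{{\mathrm{reg}}}

\title{A Miyaoka inequality for\\ nodal three-dimensional hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Our subject is the maximal number $\mu_n(d)$ of ordinary double points on a hypersurface of degree $d$ in $\PP^n(\CC)$, in the case $n=4$.

For surfaces there are two classical estimates. The semicontinuity of the spectrum gives Varchenko's bound \cite{Va}, with leading term $\frac{23}{48}d^3$. An inequality between Chern numbers gives Miyaoka's better bound \cite{Mi}, with leading term $\frac49d^3$. For threefolds only the first method has been available. Werner's dissertation \cite[Chapter VII]{We} records the inequalities
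\[
\frac38\le\varliminf_{d\to\infty}\frac{\mu_4(d)}{d^4}\le\varlimsup_{d\to\infty}\frac{\mu_4(d)}{d^4}\le\frac{11}{24}=0.4583\ldots
\]
Chmutov's folding polynomials \cite{Ch} raise the lower bound to $\frac7{18}$. The upper bound dates from 1983, and we know of no published improvement (cf.\ \cite{SLS}).

\medskip
What prevents us from applying Miyaoka's method to a threefold?

A three-dimensional node is not a quotient singularity. Moreover it has codimension three, so the inequalities of Bogomolov and Yau, which involve $c_1^2$ and $c_2$, do not count it. We get around this by projecting the threefold onto a plane. The direct images of the symmetric powers of the projected tangent sheaf form Higgs sheaves on the plane, and each node contributes a definite amount to their \emph{second} Chern character. Most of the work goes into showing that these Higgs sheaves are nearly semistable. The result is
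\[
\mu_4(d)\le\frac{40}{39\sqrt6}\,d^4+O(d^3),\qquad \frac{40}{39\sqrt6}=0.4187\ldots
\]
This constant lies below Miyaoka's $\frac49$ as well as Varchenko's $\frac{11}{24}$.

The result has a simple meaning for the small resolutions $\hat V$. To leading order, Varchenko's bound says only that $h^{2,1}(\hat V)\ge0$. Ours says that $h^{2,1}(\hat V)>0.95\,h^{3,0}(\hat V)$ in large degree.

We do not determine the exact asymptotic behavior of $\mu_4(d)$, and we obtain nothing new for small degrees. There is, however, reason to think that little room is left. The theta divisor of Varley's abelian fourfold \cite{Vr,CGS} has $10$ nodes and self-intersection $24$, and the ratio $\frac{10}{24}=0.4166\ldots$ is within half a percent of our constant.

\medskip
Chapter \ref{c1} fixes the notation. Chapter \ref{c2} introduces the sheaves, and Chapter \ref{c3} computes their Euler characteristics. The local term there is a three-dimensional relative of Wahl's local Euler characteristic \cite{Wa}.

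Chapter \ref{c4} constructs the Higgs field. The use of $\OO\oplus T$ as a Higgs bundle comes from Simpson's proof of the Miyaoka--Yau inequality \cite{S1}; see also \cite{La}.

Chapter \ref{c5} proves a criterion of Nakai--Moishezon type for direct images with a Higgs field. Without a Higgs field, such criteria go back to Zhang \cite{Zh} and were developed by Chen--Moriwaki \cite{CM} and Finski \cite{Fi}. What matters for us is that only \emph{invariant} subvarieties have to be tested.

Chapter \ref{c6} supplies the estimates for the tangent bundle that this test requires. It uses a differentiation argument of the kind familiar from the Grauert--M\"ulich theorem and from \cite{EKL}. Chapter \ref{c7} carries out the test and finishes the proof.

\section{Problem statement}\label{c1}

Let $V=\{f=0\}\subset\PP^4(\CC)$ be a hypersurface of degree $d$ whose singular set $\mathscr S$ consists of $s$ ordinary double points.

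\begin{thm}\label{main}
There is an absolute constant $C$ such that
\[
s\le\frac{40}{39\sqrt6}\,d^4+C\,d^3 .
\]
\end{thm}

Since $s\le(d-1)^4$, we may assume that $d$ exceeds any given absolute constant, and we do so throughout. Constants in terms $O(d^i)$ are absolute. Constants in terms $O(m^i)$, where $m\to\infty$ with $V$ fixed, may depend on $V$.

The hyperplane class and its pullbacks are denoted by $H$. Projective bundles $\PP(\,\cdot\,)$ parametrize quotients, and $\xi$ is the tautological class.

We rely on two theorems about smooth complex projective surfaces.
\begin{enumerate}
\item (Simpson \cite[Proposition 3.4]{S1}, \cite[Corollary 3.8]{S2}.) With respect to an ample class, a slope semistable Higgs bundle of rank $r$ satisfies $2r\ch_2\le c_1^2$. The tensor product of two such Higgs bundles is slope semistable.
\item (Bogomolov--Sommese \cite[Corollary 6.9]{EV}.) If $N$ has simple normal crossings, then no invertible subsheaf of $\Omega^1(\log N)$ is big.
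\end{enumerate}

\section{The generic projection and related sheaves}\label{c2}

Let $\Lambda\subset\PP^4$ be a general line and $\PP'$ the blow-up of $\PP^4$ along $\Lambda$. The preimage $V'\subset\PP'$ of $V$ is the blow-up of the $d$ points of $V\cap\Lambda$; call its exceptional divisor $G$. Projection from $\Lambda$ gives a flat family of plane curves
\[
\pi\colon V'\to\PP^2 .
\]
The class of a line in $\PP^2$ and its pullbacks are denoted by $h$. Thus $h=H-G$ on $V'$.

Mather's theorem on generic projections \cite{Ma}, applied to $V_\reg$, says that $\pi$ has only stable singularities there. The plane spanned by $\Lambda$ and a node $P$ is a general plane through $P$, so it cuts out a curve whose only singularity is a node at $P$. Consequently, wherever $\pi$ is not smooth it has one of the following analytic normal forms:
\[
\begin{array}{ll}
\text{fold:}&\pi(a,z,w)=(a,\ zw),\\
\text{cusp:}&\pi(a,z,w)=(a,\ z^3+az+w^2),\\
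\text{node of $V$:}&V'=\{zw=xy\},\quad\pi=(x,y).
\end{array}
\]
The critical curve $R$ is cut out on $V$ by the polars of the points of $\Lambda$. It does not meet $\Lambda$, and its degree is
\[
\rho=d(d-1)^2 .
\]
Its image $B$ has only nodes and ordinary cusps. Over $U=\PP^2-\pi(\mathscr S)$, the fibers of $R\to B$ have length at most $2$.

Write $T=\pi^*T_{\PP^2}$, and let $\mathscr F\subset T$ be the image of $T_{V'}$. On $V'_\reg$ the normal forms show that $T/\mathscr F$ is a line bundle on $R$, and that locally $\mathscr F\cong\OO\oplus\mathscr I_R$. The kernel of $T_{V'}\to\mathscr F$ is $\omega_\pi^{-1}$.

Contraction with $df$ defines sheaves $\mathscr T_k$ and $\mathscr C_k$ on $V'$ through the exact sequence
\begin{equation}\label{e1}
0\to\mathscr T_k\to\Sym^kT_{\PP'}|_{V'}\to\Sym^{k-1}T_{\PP'}|_{V'}(dH)\to\mathscr C_k\to0 .
\end{equation}
Here $\mathscr T_k$ is the reflexive extension of $\Sym^kT_{V'_\reg}$, and $\mathscr C_k$ is supported on $\mathscr S$. Let $\mathscr F_k$ be the image of $\mathscr T_k$ in $\Sym^kT$. Then
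\begin{equation}\label{e2}
0\to\mathscr T_{k-1}\otimes\omega_\pi^{-1}\to\mathscr T_k\to\mathscr F_k\to0
\end{equation}
is exact. On $V'_\reg$ this holds because $\Sym^k(\OO\oplus\mathscr I_R)=\bigoplus_{j\le k}\mathscr I_R^j$ has no torsion, so that $\mathscr F_k=\Sym^k\mathscr F$. It extends across the nodes because the kernel is reflexive.

Over $U$, the first map in \eqref{e2} is a map of vector bundles which stays injective on each fiber of $\pi$. Hence $\mathscr F_k$ is flat over $U$.

Now put
\[
b=\Bigl\lceil\frac{d-1}{\sqrt6}\Bigr\rceil,\qquad M=bH+h,\qquad
\mathscr A_m=\bigoplus_{k=0}^m t^{m-k}\,\mathscr F_k\otimes\OO(mM),
\]
where $t$ is a formal variable. The class $M$ is ample on $V'$. The sheaves $\mathscr A_m$ form a graded algebra, which over $U$ is the symmetric algebra of $(\OO\oplus\mathscr F)(M)$. Let $\overline P\to\pi^{-1}(U)$ be its Proj, with tautological line bundle $\mathscr L$. The fibers of $\overline P\to U$ have dimension $3$.

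\begin{lem}\label{ample}
$\mathscr L$ is ample relative to $U$.
\end{lem}

\begin{proof}
Let $\mathscr G$ be the kernel of $T\to T/\mathscr F$, taken on the $\PP^2$-bundle $\PP'$. Linear forms separate subschemes of length $2$, so $R^1\pi_*\mathscr G(H)=0$ over $U$. Also $R^2\pi_*\mathscr G=0$. By Castelnuovo--Mumford regularity, $\mathscr G(2H)$ is relatively generated, and so is its quotient $\mathscr F(2H)$. Since $b\ge3$, the claim follows.
\end{proof}

\section{Euler characteristic calculations}\label{c3}

Let $\lambda(k)$ be the length of $\mathscr C_k$ at a node.

\begin{lem}\label{local}
$\lambda(k)=\frac{13}{480}k^5+O(k^4)$.
\end{lem}

\begin{proof}
Let $x,y\in\CC^4$. Then $\lambda(k)$ is the dimension of the part of $y$-degree $k-1$ in the cokernel of
\[
e=\sum x_i\,\partial/\partial y_i\qquad\text{on}\qquad\CC[x,y]/(x\cdot x).
\]
We use the classical decomposition under $O_4\times GL_2$ (see \cite{KV,Ho}):
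\[
\CC[x,y]=\CC[x\cdot x,\ x\cdot y,\ y\cdot y]\otimes\bigoplus_{p\ge q\ge0}E_{p,q}\otimes F_{p,q}.
\]
Here $E_{p,q}$ and $F_{p,q}$ are the irreducible representations of $O_4$ and $GL_2$ belonging to the partition $(p,q)$. The dimension of $E_{p,q}$ is $2((p+1)^2-q^2)$ for $q>0$, and $(p+1)^2$ for $q=0$.

The operator $e$ lies in $\mathfrak{gl}_2$. On $F_{p,q}$ it has a single Jordan block, of size $p-q+1$, generated in $y$-degree $p$. Modulo $x\cdot x$, on the forms of degree $j$ in $x\cdot y$ and $y\cdot y$, it has a single block of size $j+1$, generated in $y$-degree $2j$. The cokernel on the tensor product of these two blocks is
\[
\CC[u,v]/(u^{p-q+1},\,v^{j+1},\,u+v).
\]
It has one basis vector in each $y$-degree $p+2j-i$ with $0\le i\le\min(p-q,j)$.

Eliminating $j$, we find that $\lambda(k)$ is the sum of $\dim E_{p,q}$ over all triples $(p,q,i)$ with
\[
q,i\ge0,\qquad q+i\le p,\qquad p+i\le k-1,\qquad p+i\equiv k-1\pmod 2 .
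\]
Set $p=q+i+u$. The parity condition cancels the factor $2$ in the dimension, and the coefficient of $k^5$ is
\[
\int_{\substack{q,i,u\ge0\\ q+2i+u\le1}}(2qi+2qu+i^2+2iu+u^2)
=\frac12\cdot\frac{1+2+\frac12+1+2}{120}=\frac{13}{480}.\qedhere
\]
\end{proof}

\begin{prop}\label{chi}
\[
\lim_{m\to\infty}\frac{\chi(V',\mathscr A_m)}{m^5}=\frac{13}{480}\,s-\frac{d^4}{36\sqrt6}+O(d^3).
\]
\end{prop}

\begin{proof}
By \eqref{e1} and \eqref{e2}, $\chi(\mathscr A_m)$ is a combination of Euler characteristics of bundles restricted from $\PP'$, plus the telescoping sum
\[
s\sum_{k\le m}\bigl(\lambda(k)-\lambda(k-1)\bigr)=s\,\lambda(m).
\]
The first part depends only on $d$, so we may compute it on a smooth hypersurface $V_t$ of degree $d$. There it is the Euler characteristic of $m(\xi+M)$ on a divisor of class $\xi+K_\pi$ in $\PP(\OO\oplus T_{V_t'})$. Its leading coefficient is therefore $(\xi+M)^5(\xi+K_\pi)/120$.

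Put $L=dH$ and $\beta=1/\sqrt6$. Up to bounded combinations of $H$ and $h$ we have $M=\beta L$ and $K_\pi=L$. The direct image of $\xi^3+\xi^4+\cdots$ on $V'_t$ is $(1-L)/c(\Omega_{\PP'})$. Since $L^3=d^4$, we obtain
\[
(\xi+M)^5(\xi+K_\pi)=\bigl[(10\beta^3-10\beta^2)+(10\beta^2-5\beta)\bigr]d^4+O(d^3)=-\frac{10}{3\sqrt6}\,d^4+O(d^3).
\]
Now apply Lemma \ref{local}.
\end{proof}

\section{The Higgs field}\label{c4}

Let $\sigma\colon Y\to\PP^2$ be the surface obtained by the usual three blow-ups over each cusp of $B$. The reduced preimage $B'$ of $B$ has normal crossings. The variety $W=V'\times_{\PP^2}Y$ is flat over $Y$ with reduced fibers. We denote its projections again by $\pi$ and $\sigma$.

Let $\bigoplus\mathscr F'_k$ be the subalgebra of $\Sym\sigma^*T$ on $W$ generated by the $\sigma^*\mathscr F_k$ and by the logarithmic vector fields $T_Y(-\log B')$.

\begin{lem}\label{finite}
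The algebra $\bigoplus\mathscr F'_k$ is a finite module over $\bigoplus\sigma^*\mathscr F_k$. The two agree except over the cusps of $B$.
\end{lem}

\begin{proof}
At a fold or a node, every vector field tangent to $B$ lifts to $V'$. For example, at a node, a field $\delta$ with $\delta(xy)=u\,xy$ lifts to $\delta+uz\partial_z$.

It remains to consider a cusp, $c=z^3+az+w^2$. There $B$ has the equation $g=4a^3+27c^2=0$, and $\mathscr F$ is generated by
\[
\partial_a+z\partial_c,\qquad(3z^2+a)\partial_c,\qquad w\partial_c .
\]
We must show that every local section $\delta$ of $T_Y(-\log B')$ is integral over $\bigoplus\sigma^*\mathscr F_k$. Write $\delta=p\delta_0+q\delta_1$ with meromorphic coefficients, where
\[
\delta_0=2a\partial_a+3c\partial_c,\qquad\delta_1=9c\partial_a-2a^2\partial_c .
\]
We have $\delta_0g=6g$ and $\delta_1g=0$. So $p=\delta g/6g$ is holomorphic. The Euler field $\delta_0$ lifts to $V'$, so only $q\delta_1$ is in question.

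Put $r=|a|^{1/2}+|c|^{1/3}$. On $Y$ the ideal $(a^3,c^2)$ is invertible and supported on the exceptional curves. The field $\delta$ does not lower orders of vanishing along these curves. Hence $\delta a=O(r^2)$ and $\delta c=O(r^3)$. It follows that $qc=O(r^2)$ and $qa^2=O(r^3)$, both being holomorphic, and therefore $q=O(1/r)$. Now
\[
q\delta_1=9qc\,(\partial_a+z\partial_c)-\varphi\,\partial_c,\qquad\varphi=q\,(9cz+2a^2).
\]
We claim that $\varphi=O(|3z^2+a|+|w|)$. If $|z|\le2r$, this follows from the identity
\[
9cz+2a^2=(3z^2+a)(3z^2+2a)+9zw^2 .
\]
If $|z|\ge2r$, then $|3z^2+a|\ge|z|^2$, while $9cz+2a^2=O(r^3|z|)$. This proves the claim.

On a reduced complex space, a holomorphic function which is locally bounded by a constant times the generators of an ideal is integral over that ideal \cite{LT}. So $\varphi$ is integral over $(3z^2+a,w)$, and $\varphi\,\partial_c$ is integral over our algebra.
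\end{proof}

Define $\mathscr A'_m$ on $W$ as before, with $\mathscr F'_k$ in place of $\mathscr F_k$, and put
\[
\mathscr K_m=\pi_*\mathscr A'_m .
\]
This is a torsion-free sheaf on $Y$, graded by $k$. A logarithmic vector field $\delta$ acts on it by
\[
\theta_\delta=\delta\cdot\frac{\partial}{\partial t},
\]
where $\delta$ means multiplication by the corresponding section of $\mathscr F'_1$. These operators are $\OO_Y$-linear, commute with one another, and raise $k$ by one. They thus define a logarithmic Higgs field $\theta$. They are also derivations of the algebra $\bigoplus\mathscr K_m$.

\begin{prop}\label{ch2}
$\ch_2(\mathscr K_m)\ge\chi(V',\mathscr A_m)-O(m^4)$.
\end{prop}

\begin{proof}
Since $\mathscr A_m$ is flat over $U$, its pullback is a subsheaf of $\mathscr A'_m$. For the same reason, and because $R\sigma_*\OO_Y=\OO_{\PP^2}$, the pullback has the same Euler characteristic as $\mathscr A_m$.

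By Lemma \ref{finite}, $\bigoplus\mathscr A'_m$ defines a coherent sheaf on $\overline P\times_{\PP^2}Y$. Its quotient by the structure sheaf is supported over the exceptional curves, on a projective scheme of dimension at most $4$. Hence $\chi(\mathscr A'_m)=\chi(\mathscr A_m)+O(m^4)$.

By Lemma \ref{ample} and Serre's vanishing theorem, $R^1\pi_*\mathscr A'_m$ has finite support for large $m$. Thus $\chi(\mathscr K_m)\ge\chi(\mathscr A'_m)$.

Finally, $\mathscr K_m$ has rank $O(m^3)$. On a fixed general very ample curve in $Y$, its Euler characteristic is a Hilbert polynomial of degree at most $4$. So $c_1(\mathscr K_m).K_Y=O(m^4)$, and Riemann--Roch gives $\ch_2(\mathscr K_m)=\chi(\mathscr K_m)+O(m^4)$.
\end{proof}

\section{A numerical criterion for positivity}\label{c5}

By a \emph{system} we mean a graded torsion-free sheaf $\mathscr E=\bigoplus\mathscr E_k$ on $Y$ with a Higgs field $\mathscr E_k\to\mathscr E_{k+1}\otimes\Omega^1_Y(\log B')$. Subsystems are graded subsheaves preserved by the Higgs field. Degrees and slopes are taken with respect to $h$. Every system has a Harder--Narasimhan filtration by subsystems, whose extreme slopes we denote by $\mu_{\min}$ and $\mu_{\max}$. We set $\mu_{\min}(0)=+\infty$, and we take tensor products modulo torsion.

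We first put Simpson's theorems in the form we need.

\begin{lem}\label{simpson}
\begin{enumerate}
\item[a)] $\mu_{\min}(\mathscr E\otimes\mathscr E')\ge\mu_{\min}(\mathscr E)+\mu_{\min}(\mathscr E')$.
\item[b)] If $\mu_{\min}(\mathscr E)\ge0$, then $\ch_2(\mathscr E)\le\frac12\,\mu_{\max}(\mathscr E)\deg\mathscr E$.
\end{enumerate}
\end{lem}

\begin{proof}
Filter the systems so that the quotients are stable, and pass to double duals, which can only increase $\ch_2$. By the Hodge index theorem, $c_1^2\le(c_1.h)^2$. So it suffices to show that stable locally free systems satisfy $2r\ch_2\le c_1^2$ and have semistable tensor products.

After blowing up the double points of $B'$, we may assume that $B'$ has simple normal crossings. Let $A$ be ample. Choose a smooth Galois cover $g\colon Y'\to Y$ with $g^*B'=nB''$ (Kawamata's covering lemma). Then
\[
\bigoplus_k g^*\mathscr E_k\otimes\OO(kB'')
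\]
is a Higgs bundle without poles, and this construction commutes with tensor products.

This bundle is semistable with respect to $g^*(h+\epsilon A)$ when $\epsilon$ is small and $n$ is large. Indeed, its maximal destabilizing subsheaf is graded and Galois invariant, so it comes from a subsystem of $\mathscr E$. The $h$-slopes of subsystems of smaller rank stay a fixed distance below $\mu(\mathscr E)$, their $A$-slopes are bounded above, and the twist changes slopes by $O(1/n)$. Now apply Simpson's theorems and let $\epsilon\to0$, $n\to\infty$.
\end{proof}

Let $K=\CC(\PP^2)$, let $C$ be the generic fiber of $\pi$, and let $y_1,y_2$ be a basis of the generic fiber of $T_{\PP^2}$. The generic fibers of the $\mathscr K_m$ form the $K$-algebra
\[
A=\bigoplus_mA_m,\qquad A_m=H^0(C,\OO(bm))\otimes_KK[t,y_1,y_2]_m .
\]
It is generated by $A_1$, and $\operatorname{Proj}A=C\times\PP^2_K$.

Call a subspace of $A$ \emph{invariant} if it is homogeneous for both $m$ and $k$ and is preserved by $\theta$. Invariant subspaces $Q_2\subset Q_1\subset A_m$ determine the system $(\mathscr K_m\cap Q_1)/(\mathscr K_m\cap Q_2)$. We use it to define the degree and the slopes of $Q_1/Q_2$.

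\begin{thm}\label{nakai}
Suppose that for every invariant prime ideal $\mathfrak p\not\supset A_1$ we have $\deg(A/\mathfrak p)_m>0$ for large $m$. Then $\mu_{\min}(\mathscr K_m)>0$ for large $m$.
\end{thm}

\begin{proof}
Call a quotient $N$ of two invariant ideals \emph{positive} if $\mu_{\min}(N_m)\ge\epsilon m$ for some $\epsilon>0$ and all large $m$. An extension of positive modules is positive. Suppose that $A$ is not positive, and choose an invariant ideal $J$ which is maximal among those for which $A/J$ is not positive.

Suppose first that $J$ is not prime. Its minimal primes are bihomogeneous. In characteristic zero they are also preserved by every derivation that preserves $J$. So they are invariant, and their quotient rings are positive. Some product $\mathfrak p_1\cdots\mathfrak p_n$ of them lies in $J$. The ideals $J+\mathfrak p_1\cdots\mathfrak p_i$ filter $A/J$, and each successive quotient $N$ is a finite module over some $A/\mathfrak p_i$. For a suitable $m_0$, the map
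\[
N_{m_0}\otimes(A/\mathfrak p_i)_{m-m_0}\to N_m
\]
is surjective for all $m\ge m_0$, and it comes from a morphism of systems. By Lemma \ref{simpson} a), $N$ is positive. Hence $A/J$ is positive, a contradiction.

So $J$ is prime, and clearly $J\not\supset A_1$. By hypothesis some $(A/J)_{m_0}$ with $m_0>0$ has positive degree. Its maximal destabilizing subspace $Q$ is invariant and semistable, of slope $\mu>0$. Let $J'$ be the ideal generated by $J$ and $Q$. It is invariant and strictly larger than $J$, so $A/J'$ is positive. The exact sequence
\[
Q\otimes(A/J)_{m-m_0}\to(A/J)_m\to(A/J')_m\to0
\]
and Lemma \ref{simpson} a) show that the numbers $u_m=\mu_{\min}((A/J)_m)$ satisfy
\[
u_m\ge\min(\mu+u_{m-m_0},\ \epsilon m)
\]
for large $m$. So $u_m$ grows at least linearly, which is again a contradiction.
\end{proof}

\section{Estimates for the tangent bundle}\label{c6}

The line $\Lambda$ plays no role in this chapter. A point of $\PP(T_{V_\reg})$ is a point $x\in V_\reg$ together with a plane $\Pi\subset\PP^4$ through $x$ which lies in the tangent hyperplane.

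Let $Z$ be a smooth projective surface and $\phi\colon Z\to V$ a morphism with two-dimensional image. A \emph{plane field} on $Z$ is a morphism $\Pi$ from $Z$ to the Grassmannian of planes which lifts $\phi$ to $\PP(T_{V_\reg})$ over $V_\reg$. It is \emph{transversal} if at a general point it differs from the tangent plane of $\phi(Z)$. Let $\eta$ be the pullback of the Pl\"ucker class, and put
\[
\xi_Z=\eta-(d-2)H .
\]
Away from $\phi^{-1}(\mathscr S)$ this is the pullback of $\xi$.

\begin{lem}\label{bog}
Every transversal plane field satisfies $\xi_Z.H\ge-\frac{d-2}2\,H^2$.
\end{lem}

\begin{proof}
After blowing up $Z$, we may assume that the ideal of $\mathscr S$ pulls back to $\OO(-N)$, where the support of $N$ has simple normal crossings. The partial derivatives of $f$ generate this ideal. So the Gauss map is a morphism on $Z$, given by the class $(d-1)H-N$.

The tangent hyperplanes and the planes $\Pi$ now define subbundles of $\phi^*T_{\PP^4}$ of ranks $3$ and $2$. Their quotient is $\OO(\xi_Z+N)$. Thus $d\phi$ gives a $1$-form with values in $\OO(\xi_Z+N)$, which is nonzero by transversality.

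Near $N$ this form is a combination of the $d(\phi^*x_i)$, where the $x_i$ are coordinates vanishing at the node. These differentials lie in $\Omega^1_Z(\log N)(-N)$. Hence $\OO(-\xi_Z)\subset\Omega^1_Z(\log N)$, and $-\xi_Z$ is not big.

If the lemma were false, we would have $2\eta.H<(d-2)H^2$. Since $\eta^2\ge0$, this gives $\xi_Z^2>0$ and $-\xi_Z.H>0$, so $-\xi_Z$ would be big.
\end{proof}

For a general point $v\in\PP^4$, the polar surface $\Sigma_v=V\cap\{\partial_vf=0\}$ is normal, and smooth outside $\mathscr S$. The direction toward $v$ defines a subbundle $\OO(1)\subset T_V$ on $\Sigma_v-\mathscr S$. Let $T_v$ be the quotient. It has rank $2$ and determinant $\OO(4-d)$.

\begin{cor}\label{polar}
Let $D$ be a Weil divisor on $\Sigma_v$. If $\Sym^kT_v\otimes\OO(D)$ has a nonzero section outside a finite set, then
\[
D.H\ge k\,\frac{d-6}2\,d(d-1).
\]
\end{cor}

\begin{proof}
A quotient of $T_v$ of rank one defines a plane field on a resolution of $\Sigma_v$, all of whose planes contain $v$. It is transversal, because projection from $v$ is finite on $\Sigma_v$. By Lemma \ref{bog} the quotient has degree at least $-\frac{d-2}2\,d(d-1)$.

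Comparing with the determinant, we see that every subsheaf of $T_v$ has slope at most $-\frac{d-6}2\,d(d-1)$. In characteristic zero the maximal slope of $\Sym^kT_v$ is $k$ times that of $T_v$.
\end{proof}

Next we locate the curves on which $\xi$ is very negative. Let $I$ be the irreducible variety of pairs $(x,S)$, where $S$ is a smooth hyperplane section of $V$ and $x\in S$.

\begin{prop}\label{neg}
There are a dense open set $I^0\subset I$ and a closed set $\mathscr Z\subset\PP(T_{V_\reg})$, finite over a general point of $V$, with the following property. Let $\Gamma\subset\PP(T_V|_S)$ be an irreducible curve such that
\[
\bigl(\xi+\tfrac45\,dH\bigr).\Gamma<0 .
\]
If $\Gamma$ has a point over some $x$ with $(x,S)\in I^0$, then $\Gamma\subset\mathscr Z$.
\end{prop}

\begin{proof}
We cut down $\PP(T_{V_\reg})$ in two rounds. In the first round, $\mathscr D$ is the whole space. In the second, $\mathscr D$ is any prime divisor dominating $V$ that is left over from the first round. Each time we find a proper closed subset $\mathscr D'\subset\mathscr D$ which contains all the curves in question that lie in $\mathscr D$. Components which do not dominate $V$ are discarded by shrinking $I^0$. What remains after the two rounds has dimension at most $3$, and is the required $\mathscr Z$.

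Let $\mathscr G_k$ be the direct image of $\OO_{\mathscr D}(k\xi)$ on $V_\reg$. For general $S$, Bertini's theorem shows that $\mathscr D|_S$ is integral, so $\mathscr G_k|_S$ has no torsion.

\medskip\noindent
\emph{Step 1: there is an absolute constant $k$, divisible by $4$, such that $\mathscr G_k|_S(\frac34kd)$ has a nonzero section for general $S$.}

Put $\mathscr E_k=\Sym^kT_V|_S$. We have $H^1(\OO_S(j))=0$ for all $j$. The Euler sequence and the conormal sequence therefore show that $\Sym^k\Omega^1_V|_S(j)$ has no sections for $j<0$. By duality, $H^2(\mathscr E_k(\frac34kd))=0$. The same holds for the quotient $\mathscr G_k|_S(\frac34kd)$, so it is enough to make its Euler characteristic positive.

Let $A$ be a divisor on $S$ with $A.H=\alpha d^2$. By the Hodge index theorem, $A^2=\alpha^2d^3-\epsilon$ with $\epsilon\ge0$. For bounded $k$ and $\alpha$, the normal sequence and Riemann--Roch give
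\[
\chi(\mathscr E_k(A))=\Phi(k,\alpha)\,d^3-\frac\epsilon2\binom{k+2}2+O(d^2),
\]
where
\[
\Phi(k,\alpha)=\binom{k+2}2\Bigl(\frac{\alpha^2-\alpha}2+\frac16\Bigr)-\binom{k+2}3\alpha .
\]
The part of $\Phi$ of degree four is $k^2\alpha^2/4-k^3\alpha/6$.

In the first round, $\Phi(k,\frac34k)=k^4/64+O(k^3)$. We fix $k=k_0$ so that this is positive.

In the second round, $\mathscr D$ has a class $k_1\xi+D$ with $1\le k_1\le k_0$. Define $e$ by $D.H^2=e\,d^2$. The equation of $\mathscr D$ induces a nonzero section of $\Sym^{k_1}T_v\otimes\OO(D)$ on a general $\Sigma_v$, because the $\PP(T_v)$ sweep out a dense subset of $\PP(T_{V_\reg})$. Corollary \ref{polar} gives
\[
e\ge k_1\,\frac{d-6}{2d}\ge\frac{19}{40}\,k_1 .
\]
On the other hand, by Step 2 of the first round, $\mathscr D|_S$ lies in the zero divisor of a nonzero section of $\mathscr E_{k_0}(j)$ with $j\le\frac45k_0d$. Since $T_{\PP^4}$ embeds in a sum of copies of $\OO(2)$, the class $(j+2k_0)H-D$ is effective on $S$. Hence $e\le k_0$.

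Now $\mathscr G_k|_S=\mathscr E_k/\mathscr E_{k-k_1}(-D)$. Up to $O(d^2)$, the Euler characteristic we want is at least $d^3$ times
\[
\Phi\bigl(k,\tfrac34k\bigr)-\Phi\bigl(k-k_1,\tfrac34k-e\bigr)
=\Bigl(\frac5{24}\,e-\frac3{32}\,k_1\Bigr)k^3+O(k^2)\ge\frac{k^3}{192}+O(k^2).
\]
The error term depends only on $k_0$. So a sufficiently large absolute constant $k$ will do.

\medskip\noindent
\emph{Step 2: the values of the sections at a point do not depend on $S$.}

For $j\ge\frac34kd$, let $W_j(x,S)$ be the subspace of the fiber of $\mathscr G_k$ at $x$ formed by the values of the sections of $\mathscr G_k|_S(j)$. Shrink $I^0$ so that, for $j\le\frac45kd+1$, these spaces have constant dimension and all sections extend to nearby hyperplane sections. The $W_j$ are nonzero and increase with $j$. The rank of $\mathscr G_k$ is bounded and $d$ is large, so $W_j=W_{j+1}$ for some $j\le\frac45kd$. Fix this $j$.

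Let $S$ be given by a linear form $l$, and choose linear forms with $l'(x)=0$ and $l''(x)\ne0$. Let $\tau(u,v)$ be a holomorphic family of sections of $\mathscr G_k(j)$ on the surfaces $\{l+ul'+vl''=0\}$. Locally on $V$ it lifts to a family $\tilde\tau$, which is unique up to multiples of $l+ul'+vl''$. At $u=v=0$, the restriction to $S$ of
\[
l''\,\frac{\partial\tilde\tau}{\partial u}-l'\,\frac{\partial\tilde\tau}{\partial v}
\]
does not depend on the lift. It is thus a global section of $\mathscr G_k|_S(j+1)$.

Evaluating at $x$, we find that the derivative of $\tau(u,0)(x)$ lies in $W_{j+1}(x,S)=W_j(x,S)$. Hence $W_j(x,S)$ stays constant as $S$ moves through $x$. Call this space $W(x)$.

Let $\mathscr D'$ be the closure of the set of common zeros of the spaces $W(x)$ in the fibers of $\mathscr D$. It is a proper subset of $\mathscr D$. If $\Gamma\subset\mathscr D|_S$ is as in the proposition, then $(k\xi+jH).\Gamma<0$. So all sections of $\mathscr G_k|_S(j)$ vanish on $\Gamma$, and $\Gamma\subset\mathscr D'$.
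\end{proof}

\section{Estimates for $\mu_4(d)$}\label{c7}

We return to the projection. Since $\Lambda$ is general, we may assume two more things:
\begin{enumerate}
\item $\mathscr Z$ is finite over the points of $V\cap\Lambda$.
\item If $S$ is cut out by a general hyperplane through $\Lambda$, then $(x,S)\in I^0$ for all $x\in R\cap S$.
\end{enumerate}
To see the second, fix a general $S$. The points $x$ with $(x,S)\notin I^0$ form a set of dimension at most $1$. The lines in their tangent planes form a family of dimension at most $3$, so a general line of the hyperplane is not among them.

\begin{prop}\label{deg}
The hypothesis of Theorem \ref{nakai} is satisfied. Moreover,
\[
\deg\mathscr K_m=(6b^2d+24bd-\rho)\,\frac{m^4}{24}+O(m^3).
\]
\end{prop}

\begin{proof}
Let $V''$ be the blow-up of $\pi^{-1}(U)$ along $R$, with exceptional divisor $E$. The image of $\mathscr F$ in the pullback of $T$ is a vector bundle $F$ of rank $2$, and $T/F$ is the pullback to $E$ of a line bundle on $R$. The morphism $\PP(\OO\oplus F)\to\overline P$ is an isomorphism away from $R$, and $\mathscr L$ pulls back to $\xi+M$.

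Let $\ell\subset\PP^2$ be a general line. A subscript $\ell$ denotes the part of a variety lying over $\ell$. On the surface $V''_\ell$ we have
\[
H^2=H.h=d,\qquad h^2=H.E=h.E=0,\qquad E^2=-\rho,
\]
\[
c_1(F)=3h-E,\qquad c_2(F)=0 .
\]

An invariant prime $\mathfrak p$ defines a subvariety of $C\times\PP^2_K$. Let $X$ be its closure in $\PP(\OO\oplus F)$, and put $n=\dim X_\ell$. By Lemma \ref{ample}, Serre's vanishing theorem and Riemann--Roch,
\[
\deg(A/\mathfrak p)_m=\bigl((\xi+M)^n.X_\ell\bigr)\frac{m^n}{n!}+O(m^{n-1}).
\]
We must show that this intersection number is positive.

The Higgs field is given by the vector fields $y_1\partial_t$ and $y_2\partial_t$. If $X$ lies in the section $\{y_1=y_2=0\}$, then $\xi+M$ restricts to $M$, which is ample on $V'$, and we are done. Otherwise $X$ is invariant under translation of $t$. It is then the cone, with this section as vertex, over a subvariety $Z\subset\PP(F)$ which dominates $\PP^2$. With $j=\dim Z_\ell$, the intersection number equals
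\[
\nu=\sum_{i=0}^jM^i(M+\xi)^{j-i}.Z_\ell .
\]
There are three cases.

\medskip\noindent
\emph{Case $j=3$.} Here $\mathfrak p=0$, and
\[
\nu=6M^2+4M.c_1(F)-\rho=6b^2d+24bd-\rho .
\]
This is positive by the choice of $b$.

\medskip\noindent
\emph{Case $j=2$.} Here $Z$ is the zero divisor of a section of $\Sym^kF\otimes\OO(D)$ for some $k\ge0$. The pencil of polar surfaces $\Sigma_v$, $v\in\Lambda$, has the class $\Sigma=(d-1)H-E$ on $V''$, and has no base points there. We compute on $V''_\ell$:
\begin{align*}
\nu&=(3M^2+3M\xi+\xi^2)(k\xi+D)\\
&=k\,(3b^2d+15bd-\rho)+\bigl(\Sigma+(3b-d+1)H+6h\bigr).D .
\end{align*}
If $k=0$, then $D$ is a curve dominating $\ell$, and $\nu>0$.

Let $k>0$. On a general member $\Sigma_v$ of the pencil we have $F=T_v$ and $h=H$. So Corollary \ref{polar} gives
\[
\Sigma.D\ge k\bigl(\tfrac12\rho-\tfrac52\,d(d-1)\bigr).
\]
On $V''_\ell$ the bundle $F$ embeds in $\OO(2h)^{\oplus2}$, so $D+2kh$ is effective. Thus $H.D\ge-2kd$ and $h.D\ge0$. Using $3b^2d\ge\frac12\rho$, we get
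\[
\nu\ge kd\,\bigl(9b-\tfrac12(d-1)\bigr)>0 .
\]

\medskip\noindent
\emph{Case $j=1$.} Here $Z$ is a surface, the curve $Z_\ell$ is irreducible by Bertini's theorem, and $\nu=(2M+\xi).Z_\ell$. If $Z_\ell$ does not meet $E$, then $\OO(\xi)$ is a quotient of $T$ on it, and $\nu>0$.

So suppose that $Z_\ell$ meets $E$. Then $Z$ does not lie over $G$, and its image in $V$ is a surface. The quotient $T_{V'}\to F\to\OO(\xi)$ defines a plane field on a smooth projective model $\hat Z$ of $Z$ which maps to $V'$. It is transversal, because $Z$ dominates $\PP^2$. The pullback of $T_V$, twisted by $-G$, is contained in $T_{V'}$. Therefore
\begin{equation}\label{e3}
\xi.Z_\ell\ \ge\ \xi_{\hat Z}.h-G.h\ \ge\ \xi_{\hat Z}.h-H.h .
\end{equation}

We claim that $(\xi_{\hat Z}+\frac45dH).h\ge0$. Suppose not. The image of $Z_\ell$ in $V$ passes through a point of $R$. By assumption 2 and Proposition \ref{neg}, the image of $Z_\ell$ in $\PP(T_{V_\reg})$ lies in $\mathscr Z$. As $\ell$ is general, so does the image of $\hat Z$.

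By assumption 1, the plane field is then constant on each component of the pullback of $G$ to $\hat Z$. Hence $\xi_{\hat Z}.G=H.G=0$, and we may replace $h=H-G$ by $H$. This gives $\xi_{\hat Z}.H<-\frac45dH^2$, which contradicts Lemma \ref{bog}. The claim is proved.

Together with \eqref{e3}, it yields
\[
\nu\ge\bigl(2b-\tfrac45d-1\bigr)H.h .
\]
This is positive for large $d$, because $2/\sqrt6>4/5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{deg} and Theorem \ref{nakai}, we have $\mu_{\min}(\mathscr K_m)>0$ for large $m$.

On a general line $\ell$, the sheaf $\mathscr K_m$ embeds in a sum of copies of $\pi_*\OO(bmH+3mh)$. If $\OO_\ell(n)$ is a subsheaf of this, then $bmH+(3m-n)h$ is effective on $V'_\ell$. Intersecting with $H$ gives $n\le(b+3)m$. So $\mu_{\max}(\mathscr K_m)\le(b+3)m$.

By the choice of $b$, we have $6b^2d+24bd-\rho=O(d^2)$. Lemma \ref{simpson} b) now yields
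\[
\varlimsup_{m\to\infty}\frac{\ch_2(\mathscr K_m)}{m^5}\le\frac{(b+3)(6b^2d+24bd-\rho)}{48}=O(d^3).
\]
Combining this with Propositions \ref{chi} and \ref{ch2}, we obtain
\[
\frac{13}{480}\,s\le\frac{d^4}{36\sqrt6}+O(d^3).\qedhere
\]
\end{proof}

We close with the consequence for small resolutions. They need not be projective, but they are Moishezon manifolds, so their cohomology has a Hodge decomposition.

\begin{cor}
Let $\hat V$ be a small resolution of a nodal hypersurface of sufficiently large degree $d$ in $\PP^4$. Then
\[
h^{2,1}(\hat V)>0.95\;h^{3,0}(\hat V)\qquad\text{and}\qquad e(\hat V)<-0.162\,d^4 .
\]
\end{cor}

\begin{proof}
By \cite[Chapter II]{We}, we have $\beta_3(\hat V)\ge\beta_3(V_t)-2s$ and $e(\hat V)=e(V_t)+2s$. Both $\beta_3(V_t)$ and $-e(V_t)$ are $d^4+O(d^3)$, and $h^{3,0}(\hat V)=\binom{d-1}4$. Hence
\[
h^{2,1}(\hat V)\ge\tfrac{11}{24}d^4-s-O(d^3).
\]
With $c=40/(39\sqrt6)$ we have $11-24c=0.9508\ldots$ and $1-2c=0.1625\ldots$, so both inequalities follow from Theorem \ref{main}.
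\end{proof}

\end{document}
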